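# Large circles and Keplerian shear on translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boshernitzan conjectured that the geodesic flow of a translation surface exhibits Keplerian shear, and asked whether large circles equidistribute. In genus at least two, convergence was known only along sets of times of density one. We prove Keplerian shear outside a set of Hausdorff dimension at most one in every Teichmüller disc. On almost every surface in every disc, circles equidistribute along all radii, for all centres outside a set of Hausdorff dimension zero. On every square-tiled surface they equidistribute along all radii for every centre.

## 1. Introduction

Let $X$ be a compact connected translation surface of genus at least two. Let $m$ be its area measure, of mass one, $\Sigma$ its set of cone points, and $\phi^\theta_t$ the flow in the direction $e_\theta=(\cos\theta,\sin\theta)$. We normalise $d\theta$ to have mass one on $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $f\in C(X\times\mathbb T)$ put
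$$A_tf(p)=\int_{\mathbb T}f(\phi_t^\theta p,\theta)\,d\theta,\qquad \bar f=\iint f\,dm\,d\theta .$$
If $p\in\Sigma$, we also average over the outgoing rays in direction $\theta$. Call $p$ **good** if $A_tf(p)\to\bar f$ as $t\to\infty$ for every $f$.

The geodesic flow has **Keplerian shear** if, for all $f,h\in L^2(X\times\mathbb T)$,
$$\iint f(\phi^\theta_tx,\theta)\,h(x,\theta)\,dm\,d\theta\longrightarrow\int\Big(\int f\,dm\Big)\Big(\int h\,dm\Big)d\theta .$$
This holds whenever $m$-almost every point is good. To see this, take $f$ continuous and $h=h_1(x)h_2(\theta)$ with $h_2$ continuous, apply goodness to $fh_2$, and use density.

### The problems and previous results

Boshernitzan conjectured that every translation surface has Keplerian shear [Th, Open problems]. Chaika and Hubert [CH, Question 1], following Boshernitzan and Monteil, ask whether the typical surface, or every surface, is *illuminated by circles*. This means that $A_tf(p)\to\bar f$ for all $p$ and all $f\in C(X)$. Both properties hold on tori. The best previous results in higher genus are these.

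- Chaika and Hubert [CH] proved that on almost every surface in every Teichmüller disc, the circles about each point equidistribute along a set of radii of density one.
- Chaika and Forni [CF] proved that the geodesic flow of any translation surface has no nonzero eigenvalue. This gives the correlation limit above along a set of times of density one.
- Arana-Herrera, Chaika and Forni [ACF] characterised the surfaces that are weakly mixing in almost every direction.

Density of wave fronts on some special flat surfaces, including the cube, is treated in [KK]. To my knowledge, no translation surface of genus at least two was known to have Keplerian shear or to be illuminated by circles.

### New results

Identify the points of $X$ and $gX$ for $g\in SL_2(\mathbb R)$. Our properties are invariant under rotation, so we regard $g$ as a point of the Teichmüller disc $\mathbb H=SO(2)\backslash SL_2(\mathbb R)$.

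**Theorem 1.** *Let $X$ be any translation surface and $\nu$ any Borel probability measure on $X$. For all $g\in\mathbb H$ outside a set of Hausdorff dimension at most $1$, $\nu$-almost every point is good on $gX$. In particular, $gX$ has Keplerian shear for all $g$ outside such a set.*

Taking $\nu=\delta_p$ covers any prescribed centre. The next theorem treats all centres simultaneously.

**Theorem 2.** *Let $X$ be any translation surface. For almost every $g\in\mathbb H$, the following holds on $gX$. For every continuous $f$, all $\eta,\varepsilon>0$ and every compact set $K$ of regular points, the set*
$$\{(p,t)\in K\times[T,2T]:\ |A_tf(p)-\bar f|>\eta\}$$
*can be covered by $O(T^\varepsilon)$ products of a disc of radius $T^{-1/2}$ with a unit interval, as $T\to\infty$. Moreover:*

*(a) all points outside a set of Hausdorff dimension zero are good;*

*(b) there is a set $E$ of radii with $|E\cap[0,T]|=O_\varepsilon(T^\varepsilon)$ for every $\varepsilon>0$, such that $A_tf(p)\to\bar f$ for every $p$ and $f$ as $t\to\infty$ outside $E$.*

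By Fubini's theorem, Keplerian shear and the conclusions of Theorem 2 hold almost everywhere for every $SL_2(\mathbb R)$-invariant probability measure on a stratum. This includes Masur–Veech measure.

Call $X$ *square-tiled* if it is a translation cover of a flat torus, of any shape, branched over one point.

**Theorem 3.** *On a square-tiled surface every point is good. Thus every square-tiled surface is illuminated by circles and has Keplerian shear.*

These surfaces are dense in every stratum. They include the unfoldings of the cube and of billiard tables tiled edge to edge by congruent squares or equilateral triangles.

The last theorem has no hypothesis on the surface, so it applies to every rational billiard.

**Theorem 4.** *Let $X$ be any translation surface, and let $\nu$ be a probability measure with $\nu(B(x,r))\le Cr^\alpha$ for some $\alpha>0$. For every continuous $f$,*
$$\frac1T\int_0^T\!\!\int|A_tf-\bar f|^2\,d\nu\,dt\longrightarrow0 .$$
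*For all $p$ outside a set of Hausdorff dimension zero, the circles about $p$ equidistribute along a set of radii of upper density one.*

**What is not proved.** I do not show that the exceptional sets in Theorems 1 and 2(a) are empty. Boshernitzan's conjecture is established here for typical surfaces and for square-tiled surfaces, but not for every surface. The typical case of Chaika and Hubert's question is answered up to a set of centres of dimension zero.

### Method and credit

The starting point is the idea of Boos and Saussol [BS]: shear is the Rajchman property of a push-forward frequency measure, even a singular one, and decay estimates can then be fed into a Borel–Cantelli argument. Let $\sigma_\theta$ be a spectral measure of $\phi^\theta$. The relevant measure for $gX$ is the push-forward of $d\sigma_\theta(\lambda)\,d\theta$ under $(\theta,\lambda)\mapsto\lambda/|ge_\theta|$. Varying $g$ in order to vary these speeds is an idea of [CH].

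A second moment in $g$ just fails to control all times. We use a sixth moment, estimated by cone decoupling, in the tradition of Bourgain's circular maximal theorem and Wolff's work on local smoothing.

To control the centre we prove a time-dependent energy estimate of Pestov and Guillemin–Kazhdan type. The underlying Fourier calculus on flat surfaces appears in [FM]. A stationary version for eigenfunctions, with the same cutoff near the cone points, is in [OA, §3]. Theorem 3 uses a separate monodromy argument, inspired by Ratner's shearing arguments.

## 2. Preliminaries

We use the following known results.

**(F1)** [KMS] On every translation surface, $\phi^\theta$ is uniquely ergodic for almost every $\theta$. For almost every $\theta$, averages of a continuous function over regular orbit segments of length $L$ therefore converge uniformly to its mean as $L\to\infty$.

**(F2)** [Ma] There are $O(L^2)$ saddle connections of length at most $L$.

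**(F3)** [BD, Theorem 1.2, rescaled] Put $\gamma(\theta)=(1,\cos2\theta,\sin2\theta)$. Partition $\mathbb T$ into arcs $I$ of length comparable to $T^{-1/2}$. Suppose $h_I:\mathbb R^3\to\mathbb C$ has Fourier support within distance $1$ of
$$\{\zeta\gamma(\theta):\theta\in I,\ T/J\le|\zeta|\le2JT\}.$$
Then $\|\sum_I h_I\|_6\lesssim_{J,\varepsilon}T^\varepsilon(\sum_I\|h_I\|_6^2)^{1/2}$.

**(F4)** [CF, Theorem 1.3] For every translation surface and every $\lambda\ne0$, the set of $\theta$ for which $\lambda$ is an eigenvalue of $\phi^\theta$ is null.

**(F5)** [MS, §5] Let $\mathcal P$ be a translate of a unimodular planar lattice. Let $a_\tau=\operatorname{diag}(\tau^{-1},\tau)$ and let $r_\theta$ be rotation by $\theta$. For uniform $\theta$, the law of $a_\tau r_{-\theta}\mathcal P$ converges as $\tau\to\infty$. If $\mathcal P$ is a rational translate, the limit is the invariant probability measure on its closed $SL_2(\mathbb R)$-orbit. Otherwise it is Haar measure on the space of affine unimodular lattices.

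Fix a countable family $\mathcal C$ of functions $f(x,\theta)=f_0(x)e^{in\theta}$, where $f_0$ is smooth, locally constant near $\Sigma$, and has mean zero. Choose it so that, together with the continuous functions of $\theta$ alone, it spans a dense subspace of $C(X\times\mathbb T)$. For functions of $\theta$ alone, $A_tf=\bar f$. By linearity and uniform approximation, it suffices to treat $f\in\mathcal C$, for which $\bar f=0$.

Fix such an $f$ and write
$$u(t,x,\theta)=f(\phi^\theta_tx,\theta)=\sum_n u_n(t,x)e^{in\theta}.$$
At a cone point, $u$ denotes the mean over the outgoing rays. We have $|u|+|\partial_tu|\lesssim1$ and $u_0=A_tf$. Only finitely many rays from a given point hit $\Sigma$ in bounded time. Hence $u_0$ is continuous in $t$, and jointly continuous for $x\notin\Sigma$.

Throughout, $D$ is a disc whose concentric enlargement $4D$ is an embedded flat disc disjoint from $\Sigma$. Implied constants may depend on $X,f,D,\varepsilon$.

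**Lemma 5.** *For $p,p'\in2D$ and $L\ge1$,*
$$\int\sup_{0\le t\le L}|u(t,p,\theta)-u(t,p',\theta)|\,d\theta\lesssim L^4|p-p'|.$$

*Proof.* Let $\sigma=[p,p']$. If no ray of length $L$ from $\sigma$ in direction $\theta$ hits $\Sigma$, the integrand is $O(|\sigma|)$. Otherwise some ray of length at most $L$ from a cone point, in direction $\theta+\pi$, meets $\sigma$. We bound the measure of these directions.

Cut the outgoing directions at the cone points along all saddle connections of length at most $L$. Add boundedly many cuts so that all angles are less than $\pi/2$. By (F2), this gives $O(L^2)$ convex planar sectors of radius $L$, each mapping locally isometrically into $X\setminus\Sigma$.

Let $c$ be the radius of $D$. In one sector, two preimages of points of $\sigma$ are at distance at most $|\sigma|$ or at least $c$. Indeed, a segment of length less than $c$ starting on $\sigma$ stays in $3D$. The preimages are also at distance at least $c$ from the apex. So they are covered by $O(L^2)$ discs of radius $|\sigma|$, each subtending an angle $O(|\sigma|)$. Summing over the sectors proves the lemma. ∎

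## 3. An energy estimate

Let $\rho\ge0$ be smooth, supported in the unit disc, with integral one. Put $\rho_r=r^{-2}\rho(\cdot/r)$. Convolutions with $\rho_r$ are taken in the position variable, in flat charts. Define
$$P_rv=\rho_r*\rho_r*v,\qquad \Delta_r=P_r-P_{2r}.$$

**Proposition 6.** *Suppose $\nu(B(x,r))\lesssim r^\alpha$. For $T\ge1$ and sufficiently small $r$, uniformly in $k\in\mathbb Z$,*
$$\int_0^T\!\!\int_{2D}|\Delta_ru_k(t,p)|^2\,d\nu(p)\,dt\lesssim Tr^{\alpha-\varepsilon}.$$

*Proof.* Choose a smooth cutoff $\kappa_r$ which is $0$ within distance $2r$ of $\Sigma$, is $1$ beyond distance $3r$, and satisfies $|\nabla\kappa_r|\lesssim1/r$. Put $w=\kappa_r(\rho_r*u)$. With $\partial=\frac12(\partial_1-i\partial_2)$, set
$$Z=e^{i\theta}\partial+e^{-i\theta}\bar\partial,\qquad W=e^{i\theta}\partial-e^{-i\theta}\bar\partial .$$
The operator $Z$ is differentiation along $e_\theta$, so $\partial_tu=Zu$ in distributions off $\Sigma$. Consequently
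$$\dot w=Zw+R,\qquad R=-(Z\kappa_r)(\rho_r*u).$$
We have $|w|+|\dot w|\lesssim1$ and $|\nabla w|+|\nabla\dot w|+|R|\lesssim1/r$. The error $R$ is supported over a set of area $O(r^2)$. Also,
$$\|\nabla w(t)\|_{L^1(X\times\mathbb T)}\lesssim1+t.\tag{1}$$
Indeed, $u(t,\cdot,\theta)$ has bounded gradient away from the incoming separatrices of length $t$. These have total length $O(t)$, and the jumps across them are bounded. So the distributional gradient of $u(t,\cdot,\theta)$ has mass $O(1+t)$, which gives (1).

Let $w_n$ be the angular Fourier coefficients of $w$. They have compact support in $X\setminus\Sigma$, so integration by parts gives
$$E_n:=\|\partial w_n\|_2^2=\|\bar\partial w_n\|_2^2=\tfrac14\|\nabla w_n\|_2^2 .$$
Let $\Pi$ project onto the angular modes $n>k$. We have $(Zw)_n=\partial w_{n-1}+\bar\partial w_{n+1}$ and $(Ww)_n=\partial w_{n-1}-\bar\partial w_{n+1}$. Therefore
$$\operatorname{Re}\langle\Pi Zw,Ww\rangle=\sum_{n>k}(E_{n-1}-E_{n+1})=E_k+E_{k+1}.$$
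Since $\bar\partial^*=-\partial$, we also have
$$\begin{aligned}\operatorname{Re}\langle\Pi\dot w,Ww\rangle&=\operatorname{Re}\sum_{n>k}\big(\langle\dot w_n,\partial w_{n-1}\rangle+\langle\partial\dot w_n,w_{n+1}\rangle\big)\\&=\operatorname{Re}\langle\dot w_{k+1},\partial w_k\rangle+\dot\Phi,\end{aligned}$$
where
$$\Phi=\operatorname{Re}\sum_{n>k}\langle\partial w_n,w_{n+1}\rangle=\operatorname{Re}\langle\partial w,\Pi(e^{-i\theta}w)\rangle .$$
All these sums converge absolutely by Cauchy–Schwarz.

The projection $\Pi$ preserves spatial supports, so $|\langle\Pi R,Ww\rangle|\lesssim r^{-2}\cdot r^2=1$. Moreover, $|\langle\dot w_{k+1},\partial w_k\rangle|\le\frac12E_k+O(1)$. Substituting $Zw=\dot w-R$ yields
$$\tfrac12E_k\le\dot\Phi+O(1).$$

By M. Riesz's theorem, $\Pi$ is bounded on $L^s$ for $1<s<\infty$, uniformly in $k$. Hölder's inequality and (1) give
$$|\Phi(t)|\lesssim_s\|\nabla w\|_1^{1-1/s}\|\nabla w\|_\infty^{1/s}\lesssim(1+t)r^{-1/s}.$$
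Integrating in time, with $s$ large, we obtain
$$\int_0^T\|\nabla(\rho_r*u_k)\|^2_{L^2(3D)}\,dt\lesssim Tr^{-\varepsilon}.\tag{2}$$

Finally, $\Delta_ru_k=(\rho_r-\rho_{2r})*v$ with $v=(\rho_r+\rho_{2r})*u_k$. The kernel $\rho_r-\rho_{2r}$ has mean zero and $L^2$ norm $O(1/r)$. Poincaré's inequality gives
$$|\Delta_ru_k(t,p)|^2\lesssim\int_{B(p,2r)}|\nabla v(t,x)|^2\,dx.$$
Integrate against $\nu$ and in $t$, and apply (2) at the scales $r$ and $2r$. ∎

### Proof of Theorem 4

Since $\nu(\Sigma)=0$, it suffices to prove the first assertion on one disc $D$. By continuity,
$$u_0=P_{r_0}u_0+\sum_{r<r_0}\Delta_ru_0$$
pointwise on $D$, where $r$ and $r_0$ are dyadic. By Proposition 6, the sum has norm $O(r_0^{\alpha/4})$ in $L^2(D\times[0,T],\nu\otimes dt/T)$, uniformly in $T\geq1$.

For fixed $p$ and $r_0$, the function $t\mapsto P_{r_0}u_0(t,p)$ is a matrix coefficient of $f$ for the geodesic flow. By (F1), $f$ is orthogonal to the invariant functions. By (F4), the flow has no nonzero eigenvalue. Wiener's lemma shows that the mean square of this coefficient over $[0,T]$ tends to zero. Apply dominated convergence in $p$, and then let $r_0\to0$.

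For the second assertion, enumerate $\mathcal C=\{f_i\}$ and put
$$d_t(p)=\sum_i2^{-i}\min(1,|A_tf_i(p)|^2).$$
By Fatou's lemma, the Borel set where $\liminf_T T^{-1}\int_0^Td_t(p)\,dt>0$ is null for every $\nu$ as in the theorem. By Frostman's lemma, it has dimension zero. Outside this set, $d_t(p)\to0$ along a set of upper density one. ∎

## 4. Averages over ellipses

Identify $g\in\mathbb H$ with the quadratic form $q(v)=|gv|^2$, of determinant one. Identify quadratic forms $Q$ with vectors in $\mathbb R^3$ by
$$Q(\theta):=Q(e_\theta)=Q\cdot\gamma(\theta).$$
Circles on $gX$ are ellipses on $X$, so we define
$$A^q_tf(p)=\int f\big(\phi^\theta_{t/\sqrt{q(\theta)}}\,p,\theta\big)\,d\theta .$$

The angle $\theta'=\arg(ge_\theta)$ satisfies $d\theta'=d\theta/q(\theta)$. Thus the circle average of $F$ on $gX$ equals $A_t^qf$, where $f(x,\theta)=F(x,\theta')/q(\theta)$ and $\bar f=\bar F$. It therefore suffices to prove Theorems 1 and 2 for $A^q_tf$ with $f\in\mathcal C$.

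Fix a compact set $\mathcal K\subset\mathbb H$, and let $T$ run over powers of two. For $q\in\mathcal K$ and $t\in[T,2T]$, put $Q=(T/t)^2q$. These forms lie in a fixed compact set $\mathcal Q$ of positive definite forms. Let $B\subset\mathbb R^3$ be a ball containing the unit neighbourhood of $\mathcal Q$. Choose $\beta\in C_c^\infty(0,\infty)$ equal to $1$ at all values $Q(\theta)$ with $Q\in\mathcal Q$. Define
$$G_p(\theta,z)=\beta(z)\,u(Tz^{-1/2},p,\theta),\qquad \mathcal RG(Q)=\int G(\theta,Q\cdot\gamma(\theta))\,d\theta,$$
with $G_p=0$ for $z\le0$. Then
$$A_t^qf(p)=\mathcal RG_p(Q).\tag{3}$$

Let $\chi$ be a Schwartz function with $\hat\chi=1$ on $[-1,1]$ and $\hat\chi=0$ outside $[-2,2]$. Put $\chi_\lambda(z)=\lambda\chi(\lambda z)$. For $2\le J\le T$, define
$$G^J=(\chi_{JT}-\chi_{T/J})*_zG .$$
Its frequencies in $z$ satisfy $T/J\le|\zeta|\le2JT$.

**Lemma 7.** *As $J\to\infty$, we have $\mathcal RG_p-\mathcal RG_p^J\to0$ uniformly in $p\in X$, $Q\in\mathbb R^3$ and $T\ge J$.*

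*Proof.* Since $|\partial_zG_p|\lesssim T$, we have $|G_p-\chi_{JT}*G_p|\lesssim1/J$.

For the low frequencies, a change of variables gives
$$\chi_{T/J}*G_p(\theta,z)=\int k(\tau)u(\tau,p,\theta)\,d\tau,$$
where
$$k(\tau)=\chi_{T/J}(z-T^2/\tau^2)\,\beta(T^2/\tau^2)\,2T^2/\tau^3\qquad(\tau>0).$$
Here $\|k\|_1\lesssim1$ and $\|k'\|_1\lesssim1/J$. Replacing $u$ by its average over $[\tau,\tau+L]$ therefore costs $O(L/J)$.

Let $b_L(\theta)$ be the supremum of the absolute averages of $f_0$ over regular orbit segments of length $L$ in direction $\theta$. We have shown that $|\chi_{T/J}*G_p|\lesssim b_L(\theta)+L/J$. By (F1) and dominated convergence, $\int b_L\,d\theta\to0$. Take $L=\sqrt J$. ∎

**Lemma 8.** *Fix $J$. Suppose $G$ on $\mathbb T\times\mathbb R$ satisfies $\|G\|_\infty+\|G\|_2\lesssim1$ and has $z$-frequencies in $T/J\le|\zeta|\le2JT$. Let $G_n(z)$ be its angular Fourier coefficients. There is $C=C(J,B)$ such that*
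$$\int_B|\mathcal RG|^6\,dQ\lesssim T^{-2+\varepsilon}\sum_{|n|\le CT}\|G_n\|_2^2+T^{-100}.$$

*Proof.* We first prove
$$\int_B|\mathcal RG|^6\lesssim T^{-2+\varepsilon}\|G\|_2^2.\tag{4}$$
Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $B$ and with $\hat\psi$ supported in the unit ball. For the arcs $I$ in (F3), put $h_I=\psi\,\mathcal R(\mathbf 1_IG)$. Then $\|h_I\|_\infty\lesssim T^{-1/2}$. Writing $\hat G$ for the Fourier transform in $z$, we have
$$\hat h_I(\xi)=\frac1{2\pi}\int_I\int\hat\psi(\xi-\zeta\gamma(\theta))\,\hat G(\theta,\zeta)\,d\zeta\,d\theta .$$
So $h_I$ has the Fourier support required in (F3).

The kernel $|\hat\psi(\xi-\zeta\gamma(\theta))|$ has integral $O(1)$ in $\xi$. For fixed $\xi$, it restricts $\zeta$ to an interval of bounded length. Since $|\zeta|\ge T/J$, it then restricts $\theta$ to a set of measure $O(1/T)$. Schur's test gives $\|h_I\|_2^2\lesssim T^{-1}\|\mathbf 1_IG\|_2^2$.

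There are $O(T^{1/2})$ arcs. By (F3) and Hölder's inequality,
$$\Big\|\sum_I h_I\Big\|_6^6\lesssim T^{1+\varepsilon}\sum_I\|h_I\|_\infty^4\|h_I\|_2^2\lesssim T^{-2+\varepsilon}\|G\|_2^2 .$$
This proves (4).

Now let $V$ be a de la Vallée Poussin operator in $\theta$, with multiplier $1$ for $|n|\le CT/2$ and $0$ for $|n|>CT$. It is uniformly bounded on $L^\infty$. Applying (4) to $VG$ gives the main term. The remainder is
$$\mathcal R(G-VG)(Q)=\frac1{2\pi}\iint\hat G(\theta,\zeta)\,(1-V)\big[e^{i\zeta Q(\cdot)}\big](\theta)\,d\theta\,d\zeta .$$
Shift the contour to $\operatorname{Im}\theta=\pm1$. For $Q\in B$ and $|\zeta|\le2JT$, this bounds the $n$th Fourier coefficient of $e^{i\zeta Q(\theta)}$ by $e^{C'T-|n|}$, where $C'=C'(J,B)$. For large $C$, the remainder is therefore $O(e^{-T})$ on $B$. ∎

## 5. Proofs of Theorems 1 and 2

Fix $f\in\mathcal C$, $\mathcal K$ and $0<\eta<1$. By Lemma 7 and (3), we can choose $J$ such that, for all $T\ge J$, the function $H(p,Q)=\mathcal RG_p^J(Q)$ satisfies
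$$|A_t^qf(p)-H(p,Q)|\le\eta/2.\tag{5}$$
Constants may now depend on these choices. We have $|H|\lesssim1$ and $|\nabla_QH|\lesssim T$.

### Proof of Theorem 1

Fix $p\in X$. Lemma 8 gives $\int_B|H(p,Q)|^6\,dQ\lesssim T^{-2+\varepsilon}$. If $|H(p,Q)|>\eta/2$, then $|H(p,\cdot)|>\eta/4$ on a ball about $Q$ of radius comparable to $1/T$. Thus $\{Q\in\mathcal Q:|H(p,Q)|>\eta/2\}$ meets only $O(T^{1+\varepsilon})$ cubes of the grid of side $1/T$.

The map $Q\mapsto q=Q/\sqrt{\det Q}$ is Lipschitz near $\mathcal Q$. By (5), the set
$$\Big\{q\in\mathcal K:\sup_{T\le t\le2T}|A^q_tf(p)|>\eta\Big\}$$
is covered by $O(T^{1+\varepsilon})$ discs of radius $O(1/T)$. The points lying in infinitely many of these sets form a set of dimension at most $1$, since $\sum_TT^{1+\varepsilon-s}<\infty$ for $s>1+\varepsilon$. Taking a countable union over $f,\eta,\mathcal K$ proves the theorem for $\nu=\delta_p$.

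For general $\nu$, consider the Borel set
$$N=\{q:\nu(\{p:p\text{ is not good for }q\})>0\}.$$
Suppose $\dim N>1$. By Frostman's lemma, $N$ carries a probability measure $\lambda$ that vanishes on every set of dimension at most $1$. Each $p$ is then good for $\lambda$-almost every $q$. Fubini's theorem contradicts the definition of $N$. ∎

### Proof of Theorem 2

Fix a disc $D$. Let $r_0$ be dyadic and comparable to $T^{-1/2}$, and let $r_1=T^{-5}$. By Lemma 5, $H$ is $O(T^4)$-Lipschitz in $p\in2D$. Hence, on $D\times\mathcal Q$,
$$H=P_{r_0}H+\sum_{r_1\le r<r_0}\Delta_rH+O(1/T),\tag{6}$$
where the sum is over dyadic $r$. Write $H_{r_0}=P_{r_0}H$, and $H_r=\Delta_rH$ for $r<r_0$. We claim that all these pieces satisfy
$$\int_{2D}\int_B|H_r|^6\,dQ\,dp\lesssim T^{-1+\varepsilon}r^2.\tag{7}$$

Convolution in $p$ commutes with $\mathcal R$ and with the cutoff in $z$-frequency. So Lemma 8 applies to each $H_r(p,\cdot)$. For $r=r_0$, it gives the bound $T^{-2+\varepsilon}$, which is (7).

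For $r<r_0$, the $n$th angular coefficient of $\Delta_rG_p$ is $\beta(z)\Delta_ru_n(Tz^{-1/2},p)$. The frequency cutoff is bounded on $L^2(dz)$. Lemma 8 therefore bounds the left side of (7) by a constant times
$$T^{-2+\varepsilon}\sum_{|n|\le CT}\frac1T\int_0^{O(T)}\!\!\int_{2D}|\Delta_ru_n(t,p)|^2\,dp\,dt+T^{-100}.$$
By Proposition 6 with $\nu=m$ and $\alpha=2$, this is $O(T^{-1+\varepsilon}r^{2-\varepsilon}+T^{-100})$. Since $r\ge T^{-5}$, we obtain (7) after renaming $\varepsilon$.

There are $O(\log T)$ pieces in (6). For large $T$, if $|H(p,Q)|>\eta/2$, then $|H_r(p,Q)|>c/\log T$ for some $r$, where $c>0$ is fixed. We have $|\nabla_pH_r|\lesssim1/r$ and $|\nabla_QH_r|\lesssim T$.

Divide $(p,Q)$-space into boxes, each the product of a square of side $r$ and a cube of side $1/T$. Suppose a box contains a point of $D\times\mathcal Q$ where $|H_r|>c/\log T$. By the gradient bounds, the integral of $|H_r|^6$ over this box and its neighbours is $\gtrsim(\log T)^{-11}r^2T^{-3}$. By (7), the total number of such boxes, over all $r$, is $O(T^{2+\varepsilon})$ for every $\varepsilon>0$.

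Let $n_T(q)$ count those boxes whose cube meets the ray $\mathbb R_+q$. Each cube projects to a set of area $O(T^{-2})$ in $\mathbb H$. Thus
$$\int_{\mathcal K}n_T(q)\,dq\lesssim T^\varepsilon .$$
It follows that $\sum_TT^{-2\varepsilon}n_T(q)<\infty$ almost everywhere. So for almost every $q$, we have $n_T(q)=O(T^\varepsilon)$ for every $\varepsilon>0$.

For fixed $q$, the condition that $(T/t)^2q$ lies in a given cube restricts $t$ to an interval of length $O(1)$. Each square has diameter $O(T^{-1/2})$. Together with (5), this proves the covering statement on $D$. Taking countably many $f,\eta,\mathcal K,D$ proves it in general.

(a) Let $p$ be a regular point that is not good. For some $f,\eta,D$ in our countable families, and infinitely many dyadic $T$, it lies in one of the $O(T^\varepsilon)$ covering discs. The sum $\sum_TT^{\varepsilon-s/2}$ converges for $s>2\varepsilon$. So these points form a set of dimension zero.

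(b) On $gX$, choose a dense sequence $(f_i)$ of continuous functions and a compact exhaustion $(K_i)$ of the regular points. Let $E_i$ be the set of $t$ such that $\sup_{K_i}|A_tf_l-\bar f_l|>1/i$ for some $l\le i$. By the covering statement, there are increasing dyadic numbers $T_i$ with $|E_i\cap[T,2T]|\le T^{1/i}$ for all dyadic $T\ge T_i$. The set
$$E=\bigcup_iE_i\cap[T_i,T_{i+1})$$
has the required size and works at all regular points. By Theorem 1, the finitely many cone points are good for almost every $g$. ∎

## 6. Square-tiled surfaces: proof of Theorem 3

Let $\pi:X\to\mathbb R^2/\Lambda$ have degree $d$ and be branched only over $0$. Rescale so that $\Lambda$ is unimodular. Fix $p\in X$ and a representative $v_0\in\mathbb R^2$ of $\pi(p)$. The pull-back
$$\widetilde X=\{(v,x):\pi(x)=v_0+v \bmod\Lambda\}\longrightarrow\mathbb R^2$$
is a $d$-sheeted cover, branched only over $\mathcal P=\Lambda-v_0$. It may be disconnected. Let $\widetilde X_0$ be the component containing $(0,p)$. Its stabiliser $\Lambda_0$ has finite index in $\Lambda$, and $X=\widetilde X_0/\Lambda_0$.

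Take $f=f_0(x)e^{in\theta}\in\mathcal C$. Let $f^*(v)$ be the mean of $f_0$ on the fibre of $\widetilde X_0$ over $v$, counted with multiplicity. This function is continuous, $\Lambda_0$-periodic and of mean zero. For $\xi\ne0$, the push-forward of $e^{in\theta}d\theta$ under $\theta\mapsto\xi\cdot e_\theta$ is absolutely continuous, so its Fourier transform tends to zero. Approximating $f^*$ by trigonometric polynomials gives
$$\int f^*(te_\theta)e^{in\theta}\,d\theta\longrightarrow0.\tag{8}$$
It remains to show that short arcs of the circle are evenly distributed among the sheets of $\widetilde X_0$.

We only use radii for which the planar circles involved miss $\mathcal P$. This excludes countably many $t$, which is harmless because $A_tf(p)$ is continuous in $t$.

Let $\Omega$ be the space of outgoing directions at the points of $\pi^{-1}(\pi(p))$. It is a $d$-fold cover of $\mathbb T$. We give it the lifted measure, which is preserved by the lifted rotations $\omega\mapsto\omega+s$. The directions at $p$ form a component $\Omega_p$.

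If $\omega$ lies over $\theta$, let $\mu(t,\omega)$ be the point mass at the end of the corresponding ray of length $t$. We regard it as a probability vector on the fibre over $te_\theta$, with the Euclidean norm. Nearby fibres are identified by transport along the circle $|v|=t$. Define
$$\mu_h(t,\omega)=\frac1h\int_0^h\mu(t,\omega+s)\,ds,\qquad \mathcal E(t,h)=\int_\Omega|\mu_h(t,\omega)|^2\,d\omega .$$
For each positive integer $k$, expanding the square gives
$$\mathcal E(t,h)-\mathcal E(t,kh)=\int_\Omega\frac1k\sum_{j=0}^{k-1}|\mu_h(t,\omega+jh)-\mu_{kh}(t,\omega)|^2\,d\omega.\tag{9}$$
Comparing the two averaging intervals also gives
$$|\mathcal E(t,h)-\mathcal E(t,h')|\lesssim_d|h/h'-1|.\tag{10}$$

**Lemma 9.** *For every $\delta>0$ there is $S\ge1$ such that, for every power of two $k$,*
$$\limsup_{t\to\infty}\big(\mathcal E(t,S/t^2)-\mathcal E(t,kS/t^2)\big)\le\delta^4 .$$

*Proof.* There are finitely many isomorphism classes of connected degree $d$ covers of the torus branched only over $0$. Let $\mathcal M(t,h)$ be the sum of the corresponding quantities $\mathcal E(t,h)$. We claim that $\mathcal M(t,S/t^2)$ converges for each fixed $S$.

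Expand the square in $\mathcal E$ as an average over $s,s'\in[0,S]$. For fixed $\theta$, consider
$$\sum_{\omega\text{ over }\theta}\big\langle\mu(t,\omega+s/t^2),\mu(t,\omega+s'/t^2)\big\rangle .$$
This counts the sheets fixed by the monodromy around the circular sector of radius $t$ between the two rays. If $0\in\mathcal P$, we cut a small corner off the sector at $0$.

After summing over all covers, the count depends only on the sector and on $\mathcal P$. It is unchanged when a linear map is applied to both, since that map induces a bijection between the covers. Apply $a_tr_{-\theta}$. The image of the sector is independent of $\theta$ and tends to the triangle with vertices $0,(1,s),(1,s')$.

By (F5), $a_tr_{-\theta}\mathcal P$ has a limit law. Under that law, the origin is almost surely a lattice point if $0\in\mathcal P$, and almost surely is not one otherwise. Almost surely no other lattice point lies on the boundary of the triangle. So the count is almost surely unchanged by small perturbations of the lattice and the sector. It is also bounded. Its mean therefore converges, and integrating in $s,s'$ proves the claim.

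Call the limit $\mathcal M_S$. By (9), the nonnegative sequence $\mathcal M_{2^j}$ is nonincreasing. Choose $S=2^j$ such that $\mathcal M_S$ is within $\delta^4$ of the limit of this sequence. Each cover contributes a nonnegative difference in (9), so the bound holds for our cover. ∎

For parameters $\ell,S,k$, put
$$h=S/t^2,\qquad t'=t\Big(1+\frac{\ell^2}{kS}\Big),$$
and consider the box
$$\mathcal B_\theta=\{y\,e_{\theta+xkh}:\ t\le y\le t',\ 0\le x\le1\}.$$
Its *middle part* is the subset where $1/3<x<2/3$.

**Lemma 10.** *For every $\varepsilon>0$ there are $\ell\ge1$ and $0<c<1/6$ with the following property. Let $S\ge1$, let $k$ be sufficiently large, and then let $t$ be sufficiently large. For all $\theta$ outside a set of measure $\varepsilon$:*

*(i) $\widetilde X_0$ is connected over the middle part of $\mathcal B_\theta$;*

*(ii) distinct points of $\mathcal P\cap\mathcal B_\theta$ have $x$-coordinates differing by at least $c$.*

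*Proof.* Put $\tau=\ell t/(kS)$. As $t\to\infty$, the map $a_\tau r_{-\theta}$ sends $y\,e_{\theta+xkh}$ to
$$\big(y/\tau,\ \ell x\big)+O(\ell^3/k)+o(1).$$
Since $(t'-t)/\tau=\ell$, the image of the box is close to a square of side $\ell$. The image of its middle part contains a disc of radius $\ell/10$.

By (F5), the lattices $L_\theta=a_\tau r_{-\theta}\Lambda$ equidistribute as $\tau\to\infty$. Choose a compact set of lattices containing $L_\theta$ with probability greater than $1-\varepsilon/2$ for all large $\tau$.

For one lattice and one degree $d$ cover, each component of the pull-back to the plane is connected over every sufficiently large disc. Indeed, finitely many loops realise the transitive monodromy on the components, and lattice translations permute the components. There are finitely many covers, and the lattices in our compact set are images of $\mathbb Z^2$ under a bounded set of matrices. So a single radius $\ell/10$ works for all of them. This gives (i).

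Next choose $c$ so that a Haar-random lattice has a nonzero vector in $[-2\ell,2\ell]\times[-2c\ell,2c\ell]$ with probability less than $\varepsilon/2$. For large $k$ and $t$, a failure of (ii) produces such a vector in $L_\theta$. This proves (ii). ∎

**Completion of the proof.** Given $\varepsilon>0$, take $\ell,c$ from Lemma 10. Choose $\delta<\min(\varepsilon,c/10)$, and take $S$ from Lemma 9. Then choose a large power of two $k>10/c$, and let $t$ be large.

By Lemma 9, the quantity (9) is at most $2\delta^4$. The same bound holds at radius $t'$, with the same $h$. This follows from Lemma 9 and (10), because $(t'/t)^2=1+O(\ell^2/k)$.

Write $b=\mu_{kh}(t,\omega)$ and $b'=\mu_{kh}(t',\omega)$. Call an index $0\le j<k$ *regular* if
$$|\mu_h(t,\omega+jh)-b|\le\delta\quad\text{and}\quad|\mu_h(t',\omega+jh)-b'|\le\delta .$$
By Markov's inequality, outside a set of $\omega$ of measure at most $4\delta$, all but at most $\delta k$ indices are regular. Fix such an $\omega\in\Omega_p$ whose direction satisfies Lemma 10.

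Let $z\in\mathcal P$ lie in the middle part of $\mathcal B_\theta$, with coordinate $x$. Since $ck-2>\delta k$, each of $(x-c,x)$ and $(x,x+c)$ contains an interval $[j/k,(j+1)/k]$ with $j$ regular. By (ii), the two corresponding strips of the box contain no point of $\mathcal P$. Radial transport along either strip therefore carries $\mu_h(t,\omega+jh)$ exactly to $\mu_h(t',\omega+jh)$. Hence it carries $b$ to within $2\delta$ of $b'$.

Form a loop by going out along one strip and returning along the other, using the two circles to join them. By (ii), this loop surrounds $z$ and no other point of $\mathcal P$. Its monodromy moves $b$ by at most $4\delta$.

Join these loops to a base point along the inner circle. Up to homotopy in $\mathbb R^2\setminus\mathcal P$, they are the standard generators of the fundamental group of the punctured middle part. By (i), their monodromies generate a transitive group on the fibre of $\widetilde X_0$. Any two sheets are joined by at most $d$ applications of these generators and their inverses. So any two entries of $b$ on that fibre differ by at most $4d\delta$. As $b$ is a probability vector supported on that fibre, it is within $O_d(\delta)$ of the uniform vector.

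Finally, $A_tf(p)$ is the mean over $\Omega_p$ of $e^{in\theta}\int f_0\,d\mu(t,\omega)$. The arcs defining $b$ have length $kS/t\to0$. By rotation invariance and uniform continuity of $f$, replacing $\mu(t,\omega)$ by $b$ changes this mean by $o(1)$. Therefore
$$A_tf(p)=\int f^*(te_\theta)e^{in\theta}\,d\theta+O_{d,f}(\varepsilon)+o(1).$$
By (8), and since $\varepsilon$ is arbitrary, $A_tf(p)\to0$. ∎
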